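# A polynomial-time approximation scheme for least-squares multidimensional scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given dissimilarities $d_{ij}\ge 0$, least-squares multidimensional scaling asks for points of $\mathbb R^k$ minimizing $\sum_{i<j}(|x_i-x_j|-d_{ij})^2$. We give a randomized polynomial-time $(1+\varepsilon)$-approximation for $k=1$ with arbitrary rational input, and for every fixed $k$ with polynomially bounded integer input. The best previous ratio for $k=1$ was $O(\log n)$. For $k\ge2$ only additive guarantees were known.

## 1. Introduction

The input consists of nonnegative rationals $d_{ij}=d_{ji}$ on the pairs of $[n]$, with total bit length $\langle d\rangle$. No triangle inequality is assumed. The *stress* of a configuration $X=(x_1,\dots,x_n)$ in $\mathbb R^k$ is
$$f(X)=\sum_{i<j}(|x_i-x_j|-d_{ij})^2 .$$
Write $\mathrm{OPT}=\min f$ and $\|d\|^2=\sum_{i<j}d_{ij}^2$. Minimizing stress is the basic problem of metric multidimensional scaling. It is also called $k$-Euclidean Metric Violation.

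**Previous results.** The problem is NP-hard already for $k=1$ [CD].

- For $k=1$, Dhamdhere [Dh] gave an $O(\log n)$-approximation in 2004 and left the existence of a polynomial-time approximation scheme (PTAS) open; see [ABH].
- For general $k$, Anderson, Bakshi and Hopkins [ABH] achieve $\mathrm{OPT}+\delta\|d\|^2$ in time exponential in $\mathrm{poly}(k,1/\delta)$. They pose a multiplicative PTAS as an open problem. To my knowledge, no multiplicative guarantee was known for any fixed $k\ge2$.

Related work treats other objectives. There are additive guarantees for the Kamada–Kawai objective [Dem, Bak], and a recent approximation scheme for the *number* of violated distances [Fan]. These give no approximation ratio for stress.

**New results.**

**Theorem 1.** Fix $k\ge1$ and $\varepsilon>0$. Given $d$ and $\delta\in(0,1)$, a randomized algorithm running in time $(n/\delta)^{O_{k,\varepsilon}(1)}\mathrm{poly}(\langle d\rangle)$ returns, with probability at least $2/3$, a configuration $Y$ in $\mathbb R^k$ with
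$$f(Y)\le(1+\varepsilon)\mathrm{OPT}+\delta\|d\|^2 .$$

The dependence on $1/\delta$ is polynomial, which lets us remove the additive term.

**Theorem 2.** For fixed $\varepsilon>0$, a configuration of stress at most $(1+\varepsilon)\mathrm{OPT}$ can be found with probability at least $2/3$:

- (a) for $k=1$ and arbitrary rational input, in time polynomial in $\langle d\rangle$;
- (b) for every fixed $k$ and integers $d_{ij}\le\Delta$, in time polynomial in $n\Delta$.

Part (a) answers Dhamdhere's question. Part (b) answers the question of [ABH] in every fixed dimension for polynomially bounded integers, which includes all unweighted graph metrics. For $k\ge2$ I do not obtain time polynomial in $\log\Delta$. The exponents depend on $k$ and $\varepsilon$ and are not optimized.

**Approach.** The starting point is the method of Sidiropoulos and Wang [SW] for Euclidean embeddings with outliers. They enumerate a coordinate frame, test each point separately against it, and set aside the points that fail. A square-root stability estimate [ATV] controls the remaining points, even in nearly degenerate configurations.

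We develop a least-squares form of this method and use it at every scale. We dissect a current solution $Z$ at random, as in [Ar]. Inside each cell, the unknown optimum is close to a rigid copy of $Z$, apart from outliers. Once that frame is guessed, interactions across the cell's cut can be replaced by costs on single points. For distant pairs this needs only constantly many guesses, in the spirit of [FK, GGR]. Close pairs need local frames, and leverage scores of $Z$ identify the few places where these matter. A dynamic program then improves $Z$, and we iterate.

**Conventions.** Constants in $\lesssim$, $\asymp$, $O(\cdot)$ and $c_0,c_1,\dots$ depend only on $k$. Subscripts indicate further dependence. Logarithms are binary and matrix norms are Frobenius norms. For weights $a_i$, write $a(S)=\sum_{i\in S}a_i$.

## 2. Reduction to an improvement step

Let $U\ge n\ge2$ be an integer, and put $\Gamma=\{0,\dots,U\}^k$ and $L=2\log U$.

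**Proposition 3.** Fix $\varepsilon\in(0,1)$ and suppose all $d_{ij}\le U$. Let $Z$ consist of $n$ distinct points of $[0,U+1]^k\cap(\frac1n\mathbb Z)^k$. In time $U^{O_\varepsilon(1)}\mathrm{poly}(\langle d\rangle)$ one can compute a random $Y\in\Gamma^n$ such that, for every $X\in\Gamma^n$,
$$\mathbb E f(Y)\le f(X)+O(\varepsilon)\,(f(X)+f(Z)+1).$$

*Proof of Theorem 1.* Assume that $d\neq0$ and that $\varepsilon$ is small. Put $U=\lceil n/\sqrt{\varepsilon\delta}\,\rceil$, and rescale by a power of two so that $U/4<\|d\|\le U/2$. Since $\mathrm{OPT}\le\|d\|^2$, an optimal configuration has diameter at most $2\|d\|\le U$. Translating and rounding it gives $X\in\Gamma^n$ with $f(X)\le(1+\varepsilon)\mathrm{OPT}+O(n^2/\varepsilon)$.

Start with $Y^0=0$. Obtain $Z$ from $Y^t$ by adding $i/n$ to the first coordinate of point $i$, so that $f(Z)\le2f(Y^t)+n^2$. Proposition 3 gives $Y^{t+1}$ with
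$$\mathbb Ef(Y^{t+1})\le f(X)+O(\varepsilon)\big(f(X)+\mathbb Ef(Y^t)+n^2\big).$$
After $O(\log U)$ rounds, $\mathbb E[f(Y^t)-\mathrm{OPT}]\lesssim\varepsilon\,\mathrm{OPT}+\delta\|d\|^2$. Apply Markov's inequality and rescale $\varepsilon$ and $\delta$. ∎

Sections 3–7 prove Proposition 3. Fix $Z$ and a comparison configuration $X\in\Gamma^n$, which the algorithm does not know. Put
$$r_{ij}=|z_i-z_j|,\qquad R_{ij}=d_{ij}-r_{ij},\qquad F=f(X)+f(Z)+1 .$$
Then $\sum R_{ij}^2\lesssim F$ and $\sum(|x_i-x_j|-r_{ij})^2\lesssim F$.

## 3. Frames and outliers

For $s>0$, $0\le r\le s$ and $t\ge0$, define
$$h_s(t,r)=\begin{cases}(t^2-r^2)^2/s^2,&t\le2s,\\ st+(r/s)^2t^2,&t>2s.\end{cases}$$
This measures how much of the change from length $r$ to length $t$ is charged to scale $s$. It has four properties.

- **(H1)** $h_s\lesssim(t^2-r^2)^2/s^2$. If $t\le Ks$, the reverse inequality holds with a constant depending on $K$.
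- **(H2)** $h_s\lesssim s|t-r|+(r/s)^2(t-r)^2$.
- **(H3)** $h_s\ge(r/s)^2(t-r)^2$.
- **(H4)** $\sum_s h_s\lesssim(t-r)^2$ for any sequence of scales $s\ge r$ with $O(1)$ terms in each interval $[x,2x]$.

The first three follow by inspecting the two cases. For (H4), the scales $s\ge\max(r,t/2)$ contribute $(t-r)^2\sum(t+r)^2/s^2\lesssim(t-r)^2$. The scales $r\le s<t/2$ contribute $O(t^2)$, and they exist only if $t>2r$.

A *patch* is a nonempty set $S\subseteq[n]$ together with a scale $s\ge\max_{i,j\in S}r_{ij}$. All our scales lie in $[U^{-3},k(U+1)]$. A *frame* is an isometry $g$ of $\mathbb R^k$. Define
$$H_S(Y,Y')=\sum_{i,j\in S}h_s(|y_i-y'_j|,r_{ij}),\qquad D_S(Y,g)=H_S(Y,gZ),\qquad \rho_S(g,g')=H_S(gZ,g'Z).$$
The sum includes $i=j$. The *deviation* $D_S$ is a sum of single-point terms: $D_S(Y,g)=\sum_{i\in S}D_{S,i}(y_i,g)$, where $D_{S,i}$ is the sum over $j$.

**Leverage scores.** Let $\ell^S_j$ be the diagonal entries of the orthogonal projection of $\mathbb R^S$ onto $\{(A(z_j))_{j\in S}:A\text{ affine}\}$. Then $\ell^S(S)\le k+1$. By Cauchy–Schwarz, every affine map $A$, scalar or vector valued, satisfies
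$$|A(z_j)|^2\le\ell^S_j\sum_{l\in S}|A(z_l)|^2.\tag{1}$$
In particular $\ell_j^S\ge1/|S|$.

**Working in a frame.** When one frame $g$ is singled out, we apply $g^{-1}$ and assume $g=\mathrm{id}$. Put
$$u_i=y_i-z_i,\qquad M_i(z)=|y_i-z|^2-|z_i-z|^2,\qquad b_i=\sum_{j\in S}M_i(z_j)^2,\qquad \omega_{ij}=(r_{ij}/s)^2.$$
The function $M_i$ is affine and $M_i(z_i)=|u_i|^2$. So (1) gives $|u_i|^4\le\ell^S_ib_i$. Hence, for every $I\subseteq S$,
$$\sum_{i\in I}|u_i|^2\lesssim\Big(\sum_{i\in I}b_i\Big)^{1/2}.\tag{2}$$
This is our square-root stability estimate. For a second configuration $Y'$, with primed notation,
$$|y_i-y'_j|^2-r_{ij}^2=M_i(z_j)+M'_j(z_i)-2\langle u_i,u'_j\rangle.\tag{3}$$
Call $i$ an *outlier* if $|u_i|>3s$, and an *inlier* otherwise. Then
$$D_{S,i}\asymp b_i/s^2\ \text{ if }|u_i|=O(s),\qquad h_s(|y_i-z_j|,r_{ij})\asymp s|u_i|+\omega_{ij}|u_i|^2\ \text{ if $i$ is an outlier}.\tag{4}$$
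If $Y$ is a rigid copy of $Z$, then $|u_i-u_j|\le2s$, and $M_i(z_j)$ is affine in each of $z_i$ and $z_j$.

**Lemma 4 (triangle inequalities).**

- (a) $H_S(Y,Y')\lesssim D_S(Y,g)+D_S(Y',g)$.
- (b) $\rho_S(g,g')\lesssim D_S(Y,g)+D_S(Y,g')$.

*Proof.* Take $g=\mathrm{id}$.

(a) For pairs of inliers use (H1), (3), (2) and (4). For any other pair, suppose by symmetry that $|u_i|\ge|u'_j|$, so $i$ is an outlier. The distance differs from $r_{ij}$ by at most $2|u_i|$. By (H2) and (4), the term is $O(h_s(|y_i-z_j|,r_{ij}))$.

(b) Write $\rho,D,D'$ for the three quantities and put $Y'=g'Z$. Let $I$ be the set of indices that are inliers of $Y$ in both frames.

For $i\notin I$, put $a=\max(|y_i-z_i|,|y_i-g'z_i|)>3s$. Then $|z_i-g'z_j|$ differs from $r_{ij}$ by at most $2a$. By (H2) and (4), these rows contribute $O(D+D')$ to $\rho$.

If $I\neq\emptyset$, then all $|u'_j|\le8s$, so $\sum_j|u_j'|^2\lesssim s\sqrt\rho$. Also $\sum_{i\in I}|u_i|^2\lesssim s\sqrt D$. Solving (3) for $M_j'(z_i)$ and using (H1), the rows in $I$ contribute $O(D+D'+\sqrt{D\rho})$. Thus $\rho\lesssim D+D'+\sqrt{D\rho}$, which implies (b). ∎

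Fix a set $\mathcal G$ of $U^{O(1)}$ rational frames that approximates every frame with $|g(0)|=O(U)$ to within $U^{-5}$ on $[0,U+1]^k$. Products of at most $k$ reflections in integer vectors of size $U^{O(1)}$, followed by translations from a fine grid, suffice.

For a patch $S$, let $g^*_S$ minimize $D_S(X,\cdot)$ over $\mathcal G$. Put
$$a_i^S=D_{S,i}(x_i,g_S^*),\qquad \mathcal E(S)=H_S(X,X)+|S|U^{-2}.$$
These quantities appear only in the analysis.

**Lemma 5 (a good frame exists).** $a^S(S)\lesssim\mathcal E(S)$.

*Proof.* Write $t_{ij}=|x_i-x_j|$, $h_{ij}=h_s(t_{ij},r_{ij})$ and $H=H_S(X,X)$. If $t_{il}>4s$, then for every $j$,
$$st_{il}+\omega_{ij}t_{il}^2\lesssim h_{il}+h_{ij}+h_{jl}.$$
Indeed $st_{il}\le h_{il}$, and $h_{il}$ also bounds the second term if $r_{il}\ge r_{ij}/2$. Otherwise $r_{jl}\ge r_{ij}/2$, and one of $t_{ij},t_{jl}$ is at least $t_{il}/2>2s$.

Averaging over $l$, we find an anchor $l$ for which $I=\{i\in S:t_{il}\le4s\}$ satisfies
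$$\sum_{i\in S\setminus I}\ \sum_{j\in S}(st_{il}+\omega_{ij}t_{il}^2)\lesssim H.\tag{5}$$
In particular $|S\setminus I|\,|S|\,s^2\lesssim H$.

We align $Z$ with $X$ on $I$ by a standard Procrustes argument (compare [GJZ]). View both restrictions as centered $|I|\times k$ matrices. Apply an orthogonal map to $Z$ so that $X^TZ$ is symmetric positive semidefinite. The matrix $\Xi=(t_{ij}^2-r_{ij}^2)_{i,j\in I}$ satisfies $\|\Xi\|^2\lesssim s^2H$ by (H1). The matrix $G=XX^T-ZZ^T$ is the double centering of $-\Xi/2$, so $\|G\|\le\|\Xi\|/2$.

Put $V=X+Z$ and $W=X-Z$. Then $2G=WV^T+VW^T$, the matrix $V^TW$ is symmetric, and $V^TV\succeq Z^TZ$. Therefore
$$2\|G\|^2=\operatorname{tr}(W^TWV^TV)+\operatorname{tr}\big((V^TW)^2\big)\ge\|WZ^T\|^2 .$$
Squaring and summing $G_{ii}+G_{jj}=\Xi_{ij}+2G_{ij}$ gives $|I|\sum_iG_{ii}^2\lesssim\|\Xi\|^2$. Since $|x_i-z_j|^2-r_{ij}^2=G_{ii}-2(WZ^T)_{ij}$, the pairs in $I\times I$ contribute $O(H)$ to the deviation.

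After alignment, every $z_j$ with $j\in S$ is within $5s$ of $x_l$. So pairs with $i\in I$ and $j\notin I$ contribute $O(s^2)$ each, and $O(H)$ in total. The rows $i\notin I$ contribute $O(H)$ by (H2) and (5).

Finally, round the frame to $\mathcal G$. By Lemma 4(a) and (H2), the deviation remains $O(H+|S|U^{-2})$. ∎

**Lemma 6 (restriction).** Let $C\subseteq S$ be patches with scales $s'\le s$. For every $g\in\mathcal G$,
$$D_C(X,g)\lesssim(s/s')^2\,\ell^S(C)\,\big[a^S(C)+\ell^S(C)D_S(X,g)\big].$$

*Proof.* Take $g_S^*=\mathrm{id}$. For any $Y$ and $i\in C$,
$$D_{C,i}(y_i,\mathrm{id})\lesssim(s/s')^2\ell^S(C)\,D_{S,i}(y_i,\mathrm{id}).\tag{6}$$
If $i$ is an inlier at scale $s$, this follows from (H1), (4), and (1) applied to $M_i$. If $i$ is an outlier, use (H2), (4), and two consequences of (1): $|C|\le\ell^S(C)|S|$ and $\sum_{j\in C}r_{ij}^2\le\ell^S(C)\sum_{j\in S}r_{ij}^2$.

For $Y=gZ$ we also have
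$$D_{S,i}(gz_i,\mathrm{id})\lesssim\ell_i^S\rho_S(g,\mathrm{id}).\tag{7}$$
If $\max|u_i|\le6s$, apply (1) to $M_i(z_j)$ as a function of $z_i$. Otherwise all points are outliers with comparable $|u_i|$. Then (7) follows from (4), $1\le\ell_i^S|S|$ and $r_{ij}^2\le\ell_i^S\sum_lr_{lj}^2$.

By Lemma 4, $D_C(X,g)\lesssim D_C(X,\mathrm{id})+D_C(gZ,\mathrm{id})$ and $\rho_S(g,\mathrm{id})\lesssim D_S(X,g)$. Apply (6) to $X$ and to $gZ$, and then use (7). ∎

**Lemma 7 (short lists of frames).** Given $S$, $g_0\in\mathcal G$ and $\lambda,\lambda'>0$, one can compute, without knowing $X$, a list $\mathcal N_S(g_0,\lambda,\lambda')\subseteq\mathcal G$ of size $(2+\lambda/\lambda')^{O(1)}$ with the following property. If $D_S(X,g_0)\le\lambda$, then some $g$ in the list has
$$D_S(X,g)\le c_0(\mathcal E(S)+\lambda').$$

*Proof.* Let $\mathcal B=\{g\in\mathcal G:\rho_S(g,g_0)\le c\lambda\}$. For a suitable constant $c$, Lemma 4(b) shows that $g_S^*\in\mathcal B$ whenever $D_S(X,g_0)\le\lambda$. Greedily choose a maximal subset of $\mathcal B$ with all pairwise values $\rho_S>\lambda'$. Lemmas 4(a) and 5 give the stated property.

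To bound the size, it suffices to partition $\mathcal B$, for each $\gamma\le1/2$, into $\gamma^{-O(1)}$ classes within which $\rho_S\lesssim\gamma\lambda$. Take $g_0=\mathrm{id}$. As $g$ varies, the arrays $u=(u_i)$ and $M=(M_i(z_j))$ of $gZ$ lie in linear spaces of dimension $O(1)$. In any norm on such a space, a ball splits into $\gamma^{-O(1)}$ parts of relative diameter $\gamma$.

First consider frames with $\max|u_i|\le6s$. By (4) and (2), $\|M\|\lesssim s\sqrt\lambda$ and $\|u\|^2\lesssim s\sqrt\lambda$. Split both balls. Subtracting (3) for $(gZ,gZ)$ from (3) for $(gZ,g'Z)$ gives
$$|gz_i-g'z_j|^2-r_{ij}^2=M_j'(z_i)-M_j(z_i)-2\langle u_i,u_j'-u_j\rangle.$$
So $\rho_S(g,g')\lesssim\gamma^2\lambda$ within each class.

For the remaining frames, let $a$ be the largest value of $\max_i|u_i|$ among them. By (4), $\sum_{i,j}(sa+\omega_{ij}a^2)\lesssim\lambda$. Split the ball of radius $a$ in the norm $\max_i|u_i|$. Then (H2) gives $\rho_S\lesssim\gamma\lambda$ within each class. ∎

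We take $c_0\ge1$ large enough to serve also as the constant in Lemma 5.

## 4. The random dissection

Start with the box $[0,U+1]^k$. Cut each box containing at least two points of $Z$ perpendicular to a longest side, at a random position in the middle third of that side. The distribution is specified below.

For a node $v$, let $w_v$ be the length of its longest side, and let $Q_v$ be its set of indices, with scale $kw_v$. Along a path, $w_v$ shrinks by a factor at most $3$ per step and at least $3/2$ every $k$ steps. So the tree has depth $O(L)$ and $O(nL)$ nodes.

Fix an internal node. Write $w=w_v$, $Q=Q_v$ and $\ell=\ell^Q$, and let $A,B$ be the index sets of its children.

Choose $T=T(\varepsilon)\ge2$ such that $t^{14}\le\varepsilon^52^{t/2}$ for all $t\ge T$. Put $\alpha=\min(\varepsilon,2^{-T}/(13k))$ and overlay a grid of side $\alpha w$. A pair in $A\times B$ is *close* if its points in $Z$ lie in equal or touching grid cells, and *distant* otherwise. Close pairs have $r_{ij}\le2k\alpha w$, and distant pairs have $r_{ij}\ge\alpha w$.

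**Cubes.** We use the standard $2^k$ shifted dyadic systems
$$\{2^m([0,1)^k+p+(-1)^mq):m\in\mathbb Z,\ p\in\mathbb Z^k\},\qquad q\in\{0,1/3\}^k.$$
Within a system, cubes are nested or disjoint. Two points at distance $r$ share a cube of side $\sigma\in(3r,6r]$ in some system, because in each coordinate the endpoints for the two shifts are at least $\sigma/3$ apart.

A cube $C$ of side $\sigma_C$ has *depth* $\log(w/\sigma_C)$. We identify it with the patch $\{i\in Q:z_i\in C\}$ of scale $k\sigma_C$, and ignore empty cubes.

**Tiers.** For each system and each $\Lambda\in\{L,L^{1/2},L^{1/4},\dots\}$ with $\Lambda>T$, form a *tier* consisting of the cubes with depth in $(\max(T,\sqrt\Lambda),\Lambda]$. A tier has at most $\Lambda$ side lengths. Give it the parameters
$$\eta=\begin{cases}1,&\Lambda=L,\\ \Lambda^{-1/6},&\Lambda<L,\end{cases}\qquad N=\frac{\Lambda}{\varepsilon\eta^2}.$$
Then $N/\eta\le\Lambda^{3/2}/\varepsilon$, and
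$$\sum_{\rm tiers}\eta\lesssim1,\qquad\sum_{\rm tiers}\frac N\eta\lesssim\frac L\varepsilon,\qquad\Lambda\Big(\frac N\eta\Big)^4\le\varepsilon\Big(\frac w{\sigma_C}\Big)^{1/2}\ \text{ for each $C$ in the tier}.\tag{8}$$
The last inequality follows from the choice of $T$, since a cube of depth $t$ in the tier has $\Lambda<t^2$.

**Portals.** Put $\theta_C=\ell(C)w/\sigma_C$, and call $C$ *heavy* if $\theta_C\ge1/N$. The maximal heavy cubes $P$ of a tier are disjoint and do not depend on the cut. They satisfy
$$\sum_P\sigma_P/w\le(k+1)N.\tag{9}$$
A cube is *split* if it meets the cutting hyperplane. A *portal* is a split maximal heavy cube. Below, $C\subseteq P$ always refers to cubes of the same tier. For a portal $P$, define
$$\kappa_P=\max_\sigma\ \frac{\sigma_P}{\sigma}\sum_{C\subseteq P\text{ split},\ \sigma_C=\sigma}\ell^P(C)\ \ge1.$$
For nonnegative weights $a$ on $Q$, define
$$W_v(a)=\sum_{\rm tiers}\eta\Big[\frac1\Lambda\sum_{C\text{ split}}\frac w{\sigma_C}a(C)+\sum_{P\text{ portal}}\frac w{\sigma_P}a(P)\Big].$$

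**Choosing the cut.** If the cut position has density $O(1/w)$, then $C$ is split with probability $O(\sigma_C/w)$. So, for weights fixed before the cut,
$$\mathbb E\,W_v(a)\lesssim a(Q).\tag{10}$$

The Hardy–Littlewood maximal inequality says that, for a finite measure $\mu$ on $\mathbb R$, the set $\{x:\sup_t\mu[x-t,x+t]/t>\tau\}$ has length $O(\mu(\mathbb R)/\tau)$. Apply it to the projection of $\ell^P$ onto the axis being cut. The cut positions with $\kappa_P>\tau$ then have total length $O(\sigma_P/\tau)$. Hence $\mathbb E[\mathbf 1_{P\text{ split}}\sqrt{\kappa_P}]\lesssim\sigma_P/w$.

By (8)–(10) and Markov's inequality, at least half of the positions in the middle third satisfy
$$W_v(\ell)+\sum_{\rm tiers}\frac\eta N\sum_{P\text{ portal}}\sqrt{\kappa_P}\le c_1.\tag{11}$$
We choose the cut uniformly among these positions. The condition does not involve $X$, and the density is still $O(1/w)$.

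## 5. Close pairs

Fix a node, a frame $g\in\mathcal G$ and $\lambda>0$. For each portal put $\lambda_P=\lambda/(N\kappa_P)^2$. A *portal assignment* gives every portal a positive integer $m_P$ and a frame $g_P\in\mathcal N_P(g,2^{m_P}\lambda_P,\lambda_P)$, subject in each tier to
$$\sum_Pm_P\le c_2N/\eta,\qquad m_P\le c_2\log(N/\eta).\tag{12}$$
By Lemma 7 and (8), there are $2^{O(L/\varepsilon)}$ assignments. A single portal has $(N/\eta)^{O(1)}$ options.

For a split cube $C$, let $g_C=g_P$ if $C$ lies in a portal $P$ of its tier, and let $g_C=g$ otherwise. Define
$$\mathrm{pen}(Y)=\sum_{\rm tiers}\ \sum_{C\text{ split}}D_C(Y,g_C).$$
Every close pair lies in a split cube of side in $(3r_{ij},6r_{ij}]$. Since $1/n\le r_{ij}\le2k\alpha w$, this cube has depth in $(T,L]$. So (H3) and Lemma 4(a) give, for every $Y$ and every assignment,
$$\sum_{\rm close}(|y_i-y_j|-d_{ij})^2\le2\sum_{\rm close}R_{ij}^2+c_3\,\mathrm{pen}(Y).\tag{13}$$

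**Lemma 8.** Suppose $D_Q(X,g)\le\lambda$ and $W_v(a^Q)\le\lambda$. Then some portal assignment has $\mathrm{pen}(X)\lesssim\varepsilon\lambda+J_v$. Here $J_v$ does not depend on $g$ or $\lambda$, and its expectation over the cut satisfies
$$\mathbb EJ_v\lesssim\varepsilon\sum_{\rm tiers}\sum_C(\sigma_C/w)^{1/2}\mathcal E(C).$$

*Proof.* Put $\beta_C=(w/\sigma_C)(a^Q(C)+\lambda\ell(C))$. Lemma 6 gives $D_C(X,g)\lesssim\theta_C\beta_C$. By the hypothesis and (11), in each tier
$$\frac1\Lambda\sum_{C\text{ split}}\beta_C+\sum_{P\text{ portal}}\beta_P\lesssim\lambda/\eta.$$
A split cube contained in no portal is not heavy. Such cubes therefore contribute $O(\Lambda\lambda/(N\eta))=O(\varepsilon\eta\lambda)$ per tier.

For a portal, put $q_P=\sqrt{\kappa_P}+N\theta_P+N\beta_P/\lambda\ge1$. The last display and (11) give $\sum_Pq_P\lesssim N/\eta$. In particular, the tier has $O(N/\eta)$ portals, and $\kappa_P\lesssim(N/\eta)^2$.

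Let $m_P$ be the least positive integer with $D_P(X,g)\le2^{m_P}\lambda_P$. We have
$$D_P(X,g)/\lambda_P\lesssim\kappa_P^2(N\theta_P)(N\beta_P/\lambda)\le q_P^6.$$
So $m_P\lesssim\log(2q_P)$, and (12) holds for a suitable $c_2$. By Lemma 7 we can choose $g_P$ with $D_P(X,g_P)\lesssim\mathcal E(P)+\lambda_P$.

Now apply Lemma 6 inside $P$ and use the definition of $\kappa_P$:
$$\sum_{C\subseteq P\text{ split}}D_C(X,g_P)\lesssim\kappa_P\sum_{C\subseteq P\text{ split}}\frac{\sigma_P}{\sigma_C}a^P(C)+\Lambda\kappa_P^2(\mathcal E(P)+\lambda_P).$$
The terms $\Lambda\kappa_P^2\lambda_P=\Lambda\lambda/N^2$ sum to $O(\varepsilon\eta\lambda)$ per tier. The other terms sum to $O(J_v)$, where
$$J_v=\sum_{\rm tiers}\Big(\frac N\eta\Big)^4\sum_{P\text{ portal}}\Big[\sum_{C\subseteq P\text{ split}}\frac{\sigma_P}{\sigma_C}a^P(C)+\Lambda\mathcal E(P)\Big].$$
For a fixed maximal heavy cube $P$, count the bracket as zero unless $P$ is split. By Lemma 5 its expectation is $O(\Lambda(\sigma_P/w)\mathcal E(P))$. The lemma follows from (8). ∎

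## 6. Distant pairs

A *potential* is a function of the form $\psi(Y)=\sum_i\psi_i(y_i)$. Fix a node, a frame $g$, and a positive $\lambda\ge\sum_{A\times B}R_{ij}^2$. Write $D(Y_A)=\sum_{i\in A}D_{Q,i}(y_i,g)$, and likewise for $B$. Let $\mathrm{cr}(Y_A,Y_B)$ be the stress on the distant pairs.

**Lemma 9.** One can compute a family $\Psi_A$ of $O_\varepsilon(1)$ potentials on $A$ with the following property. For every $Y_B$ there is $\psi\in\Psi_A$ such that, for all $Y_A$ and all $X_A$ with $D(X_A)\le\lambda$,
$$\mathrm{cr}(Y_A,Y_B)-\mathrm{cr}(X_A,Y_B)\le\psi(Y_A)-\psi(X_A)+\varepsilon(\lambda+D(Y_B)).$$
The same holds with $A$ and $B$ exchanged.

*Proof.* Take $g=\mathrm{id}$ and rescale lengths so that $\lambda=1$. Use the notation of Section 3 for the patch $Q$. Abbreviate $D_A=D(Y_A)$ and $D_B=D(Y_B)$. On distant pairs put $e_{ij}=|y_i-y_j|-r_{ij}$, so that $\mathrm{cr}=\|e-R\|^2$ with $\|R\|\le1$. These pairs have $r_{ij}\gtrsim_\varepsilon s$. So (H3) and Lemma 4(a) give
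$$\|e\|^2\lesssim_\varepsilon D_A+D_B.\tag{14}$$

**Step 1: large $D_B$.** Let $\xi_{ij}=|y_i-y_j|-|z_i-y_j|$ on distant pairs. We claim that
$$\|\xi\|^2\lesssim_\varepsilon D_A+\sqrt{D_AD_B}.\tag{15}$$
Always $|\xi_{ij}|\le|u_i|$, so by (4) the outlier rows contribute $O_\varepsilon(D_A)$. For the other rows we use
$$|\xi_{ij}|\lesssim_\varepsilon\big(|M_i(z_j)|+|u_i|\min(|u_j|,s)\big)/s.$$
If $|z_i-y_j|<r_{ij}/2$, this holds because $|u_j|\gtrsim_\varepsilon s$. Otherwise $|z_i-y_j|\gtrsim_\varepsilon s+|u_j|$, and it follows from $|y_i-y_j|^2-|z_i-y_j|^2=M_i(z_j)-2\langle u_i,u_j\rangle$.

If $B$ has $m$ outliers, then $m^2s^2\le m|Q|s^2\lesssim D_B$. With (2), this gives $\sum_{j\in B}\min(|u_j|,s)^2\lesssim s\sqrt{D_B}$. Applying (2) to the inliers of $A$ now proves (15).

Put $a=1+D_A$ and $b=D_B$, and suppose $b\ge1$. Apply (15) to both $Y_A$ and $X_A$, and apply (14) to $(X_A,Y_B)$. By Young's inequality,
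$$\mathrm{cr}(Y_A,Y_B)-\mathrm{cr}(X_A,Y_B)\le O_\varepsilon\big(a+\sqrt{ab}+a^{1/4}b^{3/4}\big)\le K_1a+\varepsilon b/2$$
for some $K_1=O_\varepsilon(1)$ with $K_1\geq 1$. So the single potential $\psi=K_1D$ works whenever $D_B\ge K_0:=4K_1/\varepsilon$.

**Step 2: a low-rank approximation.** The distant pairs split into $O_\varepsilon(1)$ blocks $A'\times B'$, one for each pair of non-touching grid cells. Fix a nonempty block and $\gamma\in(0,1)$. We construct vectors $p_i(y_i)$ and $q_j(y_j)$ of dimension $O_{\varepsilon,\gamma}(1)$ such that
$$\sum_i|p_i|^2\lesssim_{\varepsilon,\gamma}1+D_A,\qquad\sum_j|q_j|^2\lesssim_{\varepsilon,\gamma}1+D_B,\tag{16}$$
$$\sum_{A'\times B'}(e_{ij}-\langle p_i,q_j\rangle)^2\le\gamma(1+D_A)(1+D_B).\tag{17}$$

Put $\nu=(|A'||B'|)^{-1/2}$ and $\tau=K\max(s,\nu)$, where $K\ge3$ is a large constant. Call a point *remote* if $|u_i|>\tau$. By (4), the outliers in $A'$ satisfy $|B'|\sum|u_i|^2\lesssim_\varepsilon D_A$, and symmetrically for $B'$.

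On pairs with a remote endpoint, approximate $e_{ij}$ by
$$|u_i|\mathbf 1_{i\text{ remote}}+|u_j|\mathbf 1_{j\text{ remote}}.$$
This expression vanishes on all other pairs. It has a factorization satisfying (16): write its first term as $(\sqrt{|B'|}\,|u_i|\mathbf 1_{i\text{ remote}})\cdot|B'|^{-1/2}$, and its second term symmetrically.

If $i$ is remote, the error is at most $2(s+|u_j|)$. So the total squared error in the remote rows is
$$\lesssim_\varepsilon\frac{D_A}{|B'|\tau^2}\Big(|B'|s^2+\frac{D_B}{|A'|}\Big)\le\frac{D_A(1+D_B)}{K^2}.$$
The remote columns are symmetric. Choose $K=O_{\varepsilon,\gamma}(1)$ so that together they use at most half of the allowance in (17).

For non-remote points, $(z_i,y_i)$ lies in a fixed ball of radius $O(\tau)$ in $\mathbb R^{2k}$. Partition this ball into constantly many *types* of diameter $\gamma'\max(s,\nu)$. There are two cases.

*Case $\nu\ge s$.* Replace $e_{ij}$ by a constant on each pair of types. The total squared error is $O(\gamma'^2)$. The constants are $O(K\nu)$, so type indicators scaled by $|A'|^{-1/2}$ and $|B'|^{-1/2}$ give (16).

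*Case $\nu<s$.* Write
$$e_{ij}=\frac{|y_i-y_j|^2-r_{ij}^2}{s}\cdot\frac{s}{|y_i-y_j|+r_{ij}}.$$
The second factor is $O_\varepsilon(1)$. Replace it by a constant on each pair of types, with relative error $O_\varepsilon(\gamma')$. By (14), the total squared error is $O_\varepsilon(\gamma'^2)(D_A+D_B)$.

Expand the first factor by (3). Using an orthonormal basis of the affine functions on $Q$, write $M_i(z_j)/s=\langle \mu_i,v_j\rangle$, where $\sum_j|v_j|^2\le k+1$ and $|\mu_i|^2=b_i/s^2\lesssim_K D_{Q,i}$. Treat $M_j(z_i)/s$ symmetrically. The last term is $-2\langle u_i/\sqrt s,u_j/\sqrt s\rangle$, and (2) gives $\sum|u_i|^2/s\lesssim_K\sqrt{D_A}$ over the non-remote points of $A'$, and likewise for $B'$. Multiplying these factors by type indicators gives (16).

In both cases, a small enough constant $\gamma'$ gives (17).

**Step 3: $D_B\le K_0$.** Let $\mathbf P,\mathbf Q$ be the matrices with rows $p_i,q_j$, and restrict $R$ to the block. By (14) and (17), the stress of the block is within $O_\varepsilon(\sqrt\gamma)(1+D_A)$ of
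$$\|\mathbf P\mathbf Q^T-R\|^2=\langle\mathbf P^T\mathbf P,\mathbf Q^T\mathbf Q\rangle-2\langle\mathbf P,R\mathbf Q\rangle+\|R\|^2.$$
This is a potential in $Y_A$. It depends on $Y_B$ only through $(\mathbf Q^T\mathbf Q,R\mathbf Q)$.

Here $\|\mathbf Q\|=O_{\varepsilon,\gamma}(1)$, and for each $\zeta>0$ the matrix $R$ has at most $\zeta^{-2}$ singular values above $\zeta$. So $(\mathbf Q^T\mathbf Q,R\mathbf Q)$ is within $O_{\varepsilon,\gamma}(\zeta)$ of a known ball of constant radius and constant dimension. Replace it by a nearby point of a constant-size $\zeta$-net of this ball. By (16), the potential changes by $O_{\varepsilon,\gamma}(\zeta)(1+D_A)$.

Choose $\gamma$ small, then $\zeta$ small, and sum over the blocks. We obtain $O_\varepsilon(1)$ potentials. For each $Y_B$ with $D_B\le K_0$, one of them, $\psi_0$, satisfies
$$|\mathrm{cr}(Y_A,Y_B)-\psi_0(Y_A)|\le\tfrac\varepsilon4(1+D(Y_A))\quad\text{for all }Y_A.$$
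Then $\psi=\psi_0+\frac\varepsilon4D$ has the required property. ∎

## 7. The dynamic program

Sample the whole dissection first. By Lemma 6, an internal node $v$ with parent $p$ satisfies $D_{Q_v}(X,g)\le c_4D_{Q_p}(X,g)$ for all $g\in\mathcal G$.

A *choice* at an internal node $v$ consists of:

1. a power of two $\lambda_v\in[U^{-2},U^{c_5}]$ with $\sum_{A\times B}R_{ij}^2\le\lambda_v\le2\lambda_p$;
2. a frame $g_v\in\mathcal N_{Q_v}(g_p,c_4\lambda_p,\lambda_v/(2c_0))$;
3. a portal assignment for $(g_v,\lambda_v)$;
4. potentials $\psi_A\in\Psi_A$ and $\psi_B\in\Psi_B$ from Lemma 9.

At the root, drop the condition $\lambda_v\le2\lambda_p$ and allow any $g_v\in\mathcal G$. A choice defines the potential
$$\pi_v=\psi_A+\psi_B+\varepsilon D_{Q_v}(\cdot,g_v)+c_3\,\mathrm{pen}.$$

A *state* at $v$ records the following for each proper ancestor:

- its values $\lambda$ and $g$;
- its potential $\psi$ for the side containing $v$;
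- the pairs $(m_P,g_P)$ for those of its portals that contain a point of $Q_v$.

The state determines the potential $\varphi$ obtained by summing the ancestors' potentials $\pi$ and keeping the terms indexed by $Q_v$. A state and a choice at $v$ determine the states of both children.

**Algorithm.** Compute and store one configuration for each reachable pair of a node and a state. At a nonempty leaf, minimize $\varphi$ over $\Gamma$. At an internal node, try every choice and combine the stored configurations of the two children. Keep the combination minimizing $f_{Q_v}+\varphi$, where $f_S$ is the stress on pairs within $S$. Output the configuration at the root.

### Running time

There are $U^{O_\varepsilon(1)}$ choices for each state. It remains to count the states at a node $v$.

Along the path to $v$, the numbers $\log(2\lambda_{\rm parent}/\lambda_{\rm child})$ are nonnegative integers with sum $O(L)$. So there are $2^{O(L)}$ sequences of values $\lambda$. For each sequence, the list sizes from Lemma 7 multiply to $2^{O(L)}$. The root frame and the potentials $\psi$ contribute a further factor $2^{O_\varepsilon(L)}$.

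To count portal data, divide the ancestors into $2k$ classes, according to the axis they cut and the side on which $v$ lies. Let $v_1,\dots,v_m$ be one class, from top to bottom, with longest sides $w_1,\dots,w_m$. For $v_m$ allow all $2^{O(L/\varepsilon)}$ assignments.

For $i<m$, the cut of $v_{i+1}$ lies in a middle third. So the box of $v$ is at distance at least $w_{i+1}/3$ from the cut of $v_i$. A recorded portal of $v_i$ meets both that box and that cut, so its side is at least $w_{i+1}/3\ge w_v/3$. Portals of a tier are disjoint, so only $O(1)$ per tier are recorded.

These portals have depth at most $t_i=\log(3w_i/w_{i+1})$, so only tiers with $\Lambda<t_i^2$ occur. Each portal has $(\Lambda/\varepsilon)^{O(1)}$ options, which gives $2^{O_\varepsilon(t_i)}$ possibilities for $v_i$. Finally, $\sum_it_i=O(L)$ by telescoping.

Hence there are $2^{O_\varepsilon(L)}=U^{O_\varepsilon(1)}$ states at each node.

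### Approximation guarantee

We first fix items 1–3 of a choice at every internal node, using $X$. Put
$$o_v=2c_0\mathcal E(Q_v)+W_v(a^{Q_v})+\sum_{A\times B}R_{ij}^2.$$
Working upward, let $\lambda_v$ be the least power of two that is at least $o_v$ and at least half of the value $\lambda$ at each internal child. These values lie in the permitted range for a suitable $c_5$. Since $\lambda_v\le2o_v+\frac12\sum_{\rm children}\lambda$,
$$\sum_v\lambda_v\le4\sum_vo_v.\tag{18}$$

Working downward, Lemmas 5 and 7 give permitted frames with $D_{Q_v}(X,g_v)\le\lambda_v$. Take the portal assignments from Lemma 8. Call a state *correct* if it agrees with all these data; its potentials $\psi$ may be arbitrary. Define
$$\mathrm{err}_v=4\varepsilon\lambda_v+c_3\,\mathrm{pen}_v(X)+2\sum_{\text{close at }v}R_{ij}^2,$$
and let $\mathrm{Err}_v$ be the sum of these errors over the internal nodes in the subtree of $v$.

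**Claim.** The configuration $Y$ stored for a correct state at $v$ satisfies
$$f_{Q_v}(Y)+\varphi(Y)\le f_{Q_v}(X)+\varphi(X)+\mathrm{Err}_v.$$

*Proof.* This is clear at leaves. At an internal node it suffices to exhibit one good choice. Use the data fixed above for items 1–3.

Let $\psi_A$ be the potential that Lemma 9 gives for $X_B$, and let $Y_A$ be the configuration stored for the resulting state of child $A$. This state does not involve $\psi_B$. Next let $\psi_B$ be the potential that Lemma 9 gives for $Y_A$, and let $Y_B$ be the corresponding stored configuration. Then
$$\mathrm{cr}(Y_A,X_B)-\mathrm{cr}(X_A,X_B)\le\psi_A(Y_A)-\psi_A(X_A)+2\varepsilon\lambda_v,$$
$$\mathrm{cr}(Y_A,Y_B)-\mathrm{cr}(Y_A,X_B)\le\psi_B(Y_B)-\psi_B(X_B)+\varepsilon\lambda_v+\varepsilon D(Y_A).$$
Both child states are correct. By induction, $Y=(Y_A,Y_B)$ satisfies
$$(f_A+f_B+\varphi+\pi_v)(Y)\le(f_A+f_B+\varphi+\pi_v)(X)+\mathrm{Err}_v-\mathrm{err}_v.$$
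Add these three inequalities and (13). The terms $\psi_A$, $\psi_B$ and $\mathrm{pen}(Y)$ cancel. Since $D(Y_A)\le D_{Q_v}(Y,g_v)$ and $D_{Q_v}(X,g_v)\le\lambda_v$, the claim follows. ∎

At the root, the claim gives $f(Y)\le f(X)+\sum_v\mathrm{err}_v$. We bound the expectation of each part, conditioning at every node on the cuts above it.

*The values $\lambda_v$.* The nodes containing a given pair form a path, so (H4) gives $\sum_v\mathcal E(Q_v)\lesssim F$. The weights $a^{Q_v}$ do not depend on the cut at $v$. So (10), Lemma 5 and (18) give $\mathbb E\sum_v\lambda_v\lesssim F$.

*The penalties.* Fix a dyadic cube $C$ and a point or pair in it. The nodes that contain this point or pair and have $w_v\ge\sigma_C$ satisfy $\sum_v(\sigma_C/w_v)^{1/2}\lesssim1$. Apply (H4) in each dyadic system to the bound in Lemma 8. The additive terms $U^{-2}$ total $O(nLU^{-2})=O(1)$. We obtain $\mathbb E\sum_vJ_v\lesssim\varepsilon F$, and hence $\mathbb E\sum_v\mathrm{pen}_v(X)\lesssim\varepsilon F$.

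*The residuals of close pairs.* A pair can be close at $v$ only if $r_{ij}\le2k\alpha w_v$, and it is separated there with probability $O(r_{ij}/w_v)$. Summing along its path, it is ever close with probability $O(\alpha)=O(\varepsilon)$. These terms contribute $O(\varepsilon F)$.

Thus $\mathbb Ef(Y)\le f(X)+O(\varepsilon F)$.

**Precision.** Polynomially many bits suffice throughout. The points, frames and leverage scores are rational. Lemma 7 needs its comparisons only up to a constant factor. The potentials and objective values can be computed to additive error $\varepsilon U^{-5}$, which adds $O(\varepsilon)$ over the whole tree. Cuts can be drawn from a grid of spacing $U^{-O(1)}$ much finer than every cube side and every $r_{ij}$. This changes the probability bounds only by constant factors. Proposition 3 follows. ∎

## 8. Proof of Theorem 2

**Part (b).** Let $G_{ij}=d_{1i}^2+d_{1j}^2-d_{ij}^2$, with $d_{ii}=0$. By Schoenberg's criterion [Sch], $\mathrm{OPT}=0$ exactly when $G$ is positive semidefinite of rank at most $k$. In that case a Cholesky factorization of $G/2$ gives an exact solution, with coordinates expressed by square roots.

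Otherwise $G$ has a nonzero minor of order $k+1$ or a negative principal minor of order at most $k$. This minor is an integer. It therefore differs by at least $1$ from the corresponding minor for any configuration in $\mathbb R^k$.

If a configuration has stress $\zeta^2\le1$, its matrix differs from $G$ by $O(\Delta\zeta)$ in each entry. The minor then differs by $O(\Delta^{2k+1}\zeta)$. Hence
$$\mathrm{OPT}\gtrsim\Delta^{-4k-2}.\tag{19}$$
Apply Theorem 1 with accuracy $\varepsilon/2$ and a sufficiently small $\delta\asymp\varepsilon n^{-2}\Delta^{-4k-4}$.

**Part (a).** After clearing denominators, the same test handles $\mathrm{OPT}=0$. Otherwise (19) gives $\mathrm{OPT}\ge2^{-O(\langle d\rangle)}$. We show how to improve any configuration $Z$ on the line in polynomial time.

Let $\zeta$ be a power of two with $\sqrt{f(Z)}\le\zeta<2\sqrt{f(Z)}$. Shorten every gap longer than $10\zeta$ between consecutive points to exactly $10\zeta$, obtaining $Z'$. Put
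$$d'_{ij}=d_{ij}-|z_i-z_j|+|z'_i-z'_j|.$$
Then $d'\ge0$ and $\|d'\|^2\lesssim n^4f(Z)$. The stress of $Z'$ for $d'$ equals $f(Z)$.

Every $X$ with $f(X)\le f(Z)$ can be moved by an isometry so that $|x_i-z_i|\le4\zeta$ for all $i$. To see this, note that corresponding distances in $X$ and $Z$ differ by at most $2\zeta$. Let $a$ and $b$ be the leftmost and rightmost indices of $Z$, and normalize so that $x_a=z_a=0$ and $x_b\ge0$. If $x_i\ge0$, then $|x_i-z_i|\le2\zeta$. If $x_i<0$, then
$$z_b-2\zeta+|x_i|\le x_b-x_i\le z_b-z_i+2\zeta,$$
so $|x_i-z_i|\le4\zeta$. The same statement holds for $d'$ and $Z'$.

For aligned configurations, the map $X\mapsto X-Z+Z'$ and its inverse preserve the order of points across every shortened gap. They therefore preserve every residual. So the two instances have the same optimum, and solutions of stress at most $f(Z)$ transfer in both directions.

Apply Theorem 1 to $d'$ with $\delta\asymp\varepsilon/n^4$. Transfer the result back, keeping $Z$ if the result is worse. This gives stress at most $(1+\varepsilon)\mathrm{OPT}+\varepsilon f(Z)$.

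Assume $\varepsilon\le1/2$. Starting from $Z=0$, after $O_\varepsilon(\langle d\rangle)$ such rounds the stress is $(1+O(\varepsilon))\mathrm{OPT}$. Repeating each round and keeping the best result makes the total failure probability at most $1/3$. All coordinates remain dyadic rationals of polynomial length. Rescaling $\varepsilon$ completes the proof. ∎
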